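\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{assumption}{Assumption}
\newtheorem{defin}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{dv}
\DeclareMathOperator{\conv}{conv}

\title{The Banach--Mazur Radius of $\ell_p^n$:\\ Optimality Conditions and Sharp Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For an $n$-dimensional normed space $E$, let $R(E)$ be the largest Banach--Mazur distance from $E$ to a space of the same dimension. We prove that, up to logarithmic factors, $R(\ell_p^n)=n^{\frac12+\frac13|\frac1p-\frac12|}$ for all $1\le p\le\infty$. The lower bound is a case of an inequality valid for every $E$: if $R(E)\le \rho\sqrt n$, then $E$ and $E^*$ have nearly Euclidean subspaces of dimension at least $cn/(\rho^6\log^{12}n)$. The exponent $6$ is optimal. The main tool is a bound on the support of a coordinate-wise minimum of a sparse optimization problem in terms of its local Lipschitz constants.
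\end{abstract}

\section{Introduction}

The Banach--Mazur distance between two real $n$-dimensional normed spaces is $d(E,X)=\min\|T\|\|T^{-1}\|$, the minimum being over all isomorphisms $T:E\to X$; see \cite{LS} for a survey. By John's theorem \cite{J}, every space is within $\sqrt n$ of $\ell_2^n$. Gluskin \cite{G} found two spaces at distance $cn$ from each other, so no space can serve as a substantially better center than $\ell_2^n$. Much less is known about how good a center a prescribed space is.

The subject of this paper is the problem
$$\mbox{(R):}\qquad \mbox{estimate}\quad R(E)=\max\{d(E,X):\dim X=n\},$$
first of all for the classical spaces $E=\ell_p^n$. One always has $R(E)=R(E^*)$ and $c\sqrt n\le R(E)\le n$. Earlier work has concentrated on the two situations below.

\begin{example}[Asymptotic centers]
Spaces with $R(E)=O(\sqrt n)$ are called asymptotic centers. Pe\l czy\'nski \cite{Pe} asked whether they must be uniformly Euclidean. Bourgain and Szarek \cite{BS} showed that they need not be: the direct sum of $\ell_2^{n/2}$ and $\ell_1^{n/2}$ is one. Their example still has a large Euclidean part, which raises the question of how much Euclidean structure a small radius forces.
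\end{example}

\begin{example}[The cube]
For $R(\ell_\infty^n)=R(\ell_1^n)$, the upper bound $o(n)$ of \cite{BS} was improved to $Cn^{7/8}$ by Szarek and Talagrand \cite{ST} and to $Cn^{5/6}$ by Giannopoulos \cite{Gi}. In the other direction, Szarek \cite{Sz} obtained $c\sqrt n\log n$, Tikhomirov \cite{T} the exponent $5/9$, and Hmadi and Friedland the exponent $5/8$ (see \cite{F1}). Recently Friedland, Naor and Youssef \cite{FNY} proved the upper bound $Cn^{2/3}$ using a determinant objective. Friedland \cite{F2} complemented it from below by variational sparsification with an inverse-trace objective. We claim no novelty for the exponent $2/3$ of the cube.

These results leave a polynomial gap for every $1<p<2$. Let $\theta=1/p-1/2$. The triangle inequality bounds the exponent of $R(\ell_p^n)$ from below by $\max\{1/2,\,1/6+\theta\}$ and from above by $7/6-\theta$, and the factorization of \cite{Gi} bounds it from above by $1/2+\theta/(1+\theta)$. We know of no better exponents in the literature. In particular, these bounds do not decide whether $R(\ell_4^n)=n^{1/2+o(1)}$.
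\end{example}

We show that the exponent is $1/2+\theta/3$, and that every asymptotic center has Euclidean subspaces of dimension $n$ up to a logarithmic factor. The optimal powers of the logarithm are not determined here.

Our starting point is an idea of Beck and Eldar \cite[Theorem 2.4]{BE}. A sparse vector that cannot be improved by a coordinate move satisfies a stationarity condition with a \emph{local} Lipschitz constant, which may be far smaller than the global one. In Section~\ref{sec:opt} we derive a condition of this kind for an objective that counts small singular values, and convert it into a bound on the support. This objective is a regularized inverse trace, so the approach is close in spirit to \cite{F2}; no result of \cite{F2,FNY} is used. Section~\ref{sec:main} states the lower bound for general $E$ and the upper bound for $\ell_p^n$. Their proofs are in Section~\ref{sec:proof}.

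\section{Necessary Optimality Conditions}\label{sec:opt}

\subsection{Notation and Standard Facts}

The letters $c,C,C_0,\dots$ denote positive absolute constants. We assume that $n$ is large, since bounded $n\ge2$ only affects the constants. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_F$ for the Frobenius norm, $\sigma_1\ge\sigma_2\ge\cdots$ for singular values and $\|A\|_0$ for the number of nonzero entries of $A$. The unit balls of $E$ and $\ell_p^n$ are $B_E$ and $B_p^n$, and $g$ is a standard Gaussian vector. For $S:\ell_2^n\to E$ put
$$\ell(S)=(\E\|Sg\|_E^2)^{1/2},\qquad \dv(E)=\max_{S\ne0}\ \ell(S)^2/\|S\|^2\in[1,n].$$
We use the following classical facts, which can be found in \cite{Pi,V}.
\begin{itemize}
\item[(F1)] (Milman.) $E$ has a subspace of dimension at least $c\dv(E)$ whose distance to a Euclidean space is at most $2$. Conversely, any such subspace has dimension at most $4\dv(E)$.
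\item[(F2)] (Figiel--Tomczak-Jaegermann, Pisier.) In suitable coordinates on $E$, $\E\|g\|_{E^*}^2=1$ and $(\E\|g\|_E^2)^{1/2}\le Cn\log n$.
\item[(F3)] (Sudakov.) A compact set $B\subset\R^n$ contains a Euclidean $\delta$-net $\mathcal N$ with $\log|\mathcal N|\le C\delta^{-2}(\E\max_{x\in B}\langle g,x\rangle)^2$.
\item[(F4)] (Equivalence of Gaussian moments and Paley--Zygmund.) $\|Sg\|_E\ge\ell(S)/2$ with probability at least $c$.
\item[(F5)] A $b\times s$ standard Gaussian matrix $G$, $b\ge s$, satisfies $\E\|G\|_{2\to q}\le\sqrt s+\sqrt q\,b^{1/q}$ for $q\ge2$. With probability at least $1-2e^{-t^2/2}$, its singular values are within $\sqrt s+t$ of $\sqrt b$.
\end{itemize}

\subsection{Exchange-Optimal Families}

For $M\succ0$ and vectors $v,z$, the matrix determinant lemma gives
\begin{equation}\label{exch}
\frac{\det(M-vv^T+zz^T)}{\det M}=(1-v^TM^{-1}v)(1+z^TM^{-1}z)+(v^TM^{-1}z)^2 .
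\end{equation}
Our first condition is the usual exchange argument of optimal design; see for example \cite{MSTX}.

\begin{lem}\label{lem:frame}
There are $x_1,\dots,x_{2n}\in B_E$ and coordinates in which $\sum_i x_ix_i^T=I$ and $B_E\subset B_2^n$.
\end{lem}
\begin{proof}
Maximize $\det\sum_i x_ix_i^T$ and choose coordinates making the sum equal to $I$. Some $i$ has $|x_i|^2\le1/2$. Exchanging this $x_i$ for $u\in B_E$ in (\ref{exch}) gives $(1+|u|^2)/2\le1$.
\end{proof}

The second condition exchanges several vectors at once. The passage from minors to an ellipsoid follows Matou\v sek, Nikolov and Talwar \cite{MNT}.

\begin{lem}\label{lem:basis}
Every $n$-dimensional space $X$ admits coordinates and a matrix $G\succ0$ such that $e_1,\dots,e_n\in B_X$, $u^TGu\le1$ on $B_X$, and $\tr G^{-1}\le Cn\log^2n$.
\end{lem}
\begin{proof}
Take as $e_1,\dots,e_n$ a basis of maximal determinant in $B_X$. Exchanging $j$ of its members shows that all $j\times j$ minors of a matrix with columns in $B_X$ are at most $1$ in absolute value. Let $\Sigma=\E uu^T$ for a random $u\in B_X$. A principal $j\times j$ minor of $\Sigma$ equals $1/j!$ times the expected squared minor of $j$ independent copies of $u$. Therefore
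$$\sigma_j(\Sigma)^j\le\binom nj\frac1{j!}\le\Big(\frac{e^2n}{j^2}\Big)^j,\qquad \tr\Sigma^{1/2}\le e\sqrt n\,(1+\log n).$$
Now maximize $s=\tr\Sigma^{1/2}$ over $\conv\{uu^T:u\in B_X\}$. The maximizer is nonsingular, since this set contains $I/n$ and the square root has infinite slope at $0$. First-order optimality gives $u^T\Sigma^{-1/2}u\le s$ on $B_X$. Take $G=\Sigma^{-1/2}/s$, for which $\tr G^{-1}=s^2$.
\end{proof}

\subsection{Local Lipschitz Constants}

For an $n\times n$ matrix $T$ and $\lambda>0$ define
$$P_\lambda=\lambda(\lambda I+TT^T)^{-1},\quad Q_\lambda=\lambda(\lambda I+T^TT)^{-1},\quad \kappa_\lambda(T)=\tr P_\lambda=\tr Q_\lambda .$$
Thus $\kappa_\lambda$ is a smooth count of the singular values below $\sqrt\lambda$. By interlacing, a rank-one change of $T$ changes $\kappa_\lambda$ by at most $1$. The next result takes the place of the local descent lemma of \cite{BE}.

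\begin{lem}\label{lem:local}
Let $u,o\in\R^n$ with $|o|\le1$. Put $\rho=u^T(\lambda I+TT^T)^{-1}u$, $w=o^TQ_\lambda o$ and $f(t)=\kappa_\lambda(T+tuo^T)$. Then $|f'(0)|\le2\sqrt\rho$, and for $|t|\sqrt\rho\le1/2$,
$$|f(t)-f(0)-tf'(0)|\le t^2\big(8|f'(0)|\sqrt\rho+4\rho w\big).$$
\end{lem}
\begin{proof}
Rescaling $t$, we may assume $|o|=1$. Let $M=\lambda I+TT^T$, $v=To$ and $\xi=u^TM^{-1}v$. Then $v^TM^{-1}v=1-w$. By (\ref{exch}) with $z=v+tu$, the perturbation multiplies $\det M$ by
$$\Delta=(1+t\xi)^2+t^2\zeta,\qquad \zeta=\rho w .$$
Let a dot denote $\lambda\,\partial/\partial\lambda$. We have $-\rho\le\dot\rho\le0$ and $0\le\dot w\le w$, so $|\dot\zeta|\le\zeta$. Cauchy--Schwarz gives $|\xi|,|\dot\xi|\le\sqrt\rho$. Since $\kappa_\lambda=\lambda\,\partial_\lambda\log\det M$, we get $f(t)-f(0)=\dot\Delta/\Delta$. Hence $f'(0)=2\dot\xi$ and
$$f(t)-f(0)-tf'(0)=\frac{t^2\dot\zeta-tf'(0)\,[\,t\xi(1+t\xi)+t^2\zeta\,]}{\Delta}.$$
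Here $\Delta\ge1/4$, and the bracket is at most $2|t|\sqrt\rho$ in absolute value.
\end{proof}

\subsection{Coordinate-Wise Minima}

\begin{assumption}\label{as}
$\Gamma$ is an $n\times N$ matrix with columns $|\gamma_j|\le2$, and $O$ is a $3n\times n$ matrix with rows $o_i^T$ and $\|O\|\le1$. Moreover $a\ge1$, $0<\lambda\le1$, and $k$ is an integer with $n^{2/3}\le k\le n/2$.
\end{assumption}

Put $\varepsilon=k/n$ and $\nu=\varepsilon/(24a^2)$. For an $N\times3n$ matrix $A$ with columns $A_i$, let
$$F(A)=\kappa_\lambda(\Gamma AO)+2\varepsilon\big(n-\kappa_1(\Gamma AO)\big)+\nu\sum_i\|A_i\|_1^2 .$$
The three terms are nonnegative, so $F(A)\le k$ implies
\begin{equation}\label{level}
\kappa_\lambda\le k,\qquad \kappa_1\ge n/2,\qquad \textstyle\sum_i\|A_i\|_1^2\le24a^2n .
\end{equation}
For $\tau>0$ consider
$$(\mathrm P_\tau):\qquad \min_A\ F(A)+\tau\|A\|_0 .$$
The minimum is attained, as the objective is coercive and lower semicontinuous.

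\begin{defin}
$A$ is a coordinate-wise (CW) minimum of $(\mathrm P_\tau)$ if the objective cannot be decreased by changing one entry or by erasing one row.
\end{defin}

Every optimal solution is a CW-minimum. Given $A$, let $T=\Gamma AO$, let $m_j$ be the number of nonzero entries in row $j$, and put
$$\rho_j=\gamma_j^T(\lambda I+TT^T)^{-1}\gamma_j,\qquad w_i=o_i^TQ_\lambda o_i,\qquad L_{ji}=(\rho_j+1)(w_i+\varepsilon).$$
The number $L_{ji}$ serves as the local Lipschitz constant of the entry $(j,i)$.

\begin{theorem}\label{thm:cw}
Under Assumption \ref{as}, let $0<\tau\le1/k$ and let $A$ be a CW-minimum of $(\mathrm P_\tau)$ with $F(A)\le k$. Then
\begin{itemize}
\item[(i)] $m_j\le2/\tau$ for every $j$;
\item[(ii)] all but $2n^{-1/6}k/\tau$ of the nonzero entries satisfy $400L_{ji}A_{ji}^2>\tau$;
\item[(iii)] $\tau\|A\|_0\le2n^{-1/6}k+C\big(a^2nk\tau^2\sum_jm_j(\rho_j+1)\big)^{1/3}$.
\end{itemize}
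\end{theorem}
\begin{proof}
(i) Erasing row $j$ is a rank-one change of $T$. It saves $\tau m_j$ and increases $F$ by at most $1+2\varepsilon\le2$.

(ii) Suppose that $x=A_{ji}\ne0$ and $400L_{ji}x^2\le\tau$. Since $\tau/\varepsilon\le n^{-1/3}$, we have $|x|\sqrt{\rho_j+1}\le n^{-1/6}/20$. Let $\partial_\lambda$ and $\partial_1$ be the derivatives of $\kappa_\lambda$ and $\kappa_1$ with respect to this entry. Lemma~\ref{lem:local} at level $1$, where $\rho\le4$, gives $|\partial_1|\le4$ and a remainder of at most $80t^2$.

Because $x\ne0$, the derivative of $F$ in this entry exists and vanishes. Hence
$$|\partial_\lambda|\le8\varepsilon+2\nu\|A_i\|_1 .$$
Setting the entry to zero saves $\tau$, so it must increase $F$ by at least $\tau$. The linear term of this increase is zero, and Lemma~\ref{lem:local} yields
\begin{align*}
\tau&\le x^2\big(8|\partial_\lambda|\sqrt{\rho_j}+4\rho_jw_i+160\varepsilon+\nu\big)\\
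&\le200L_{ji}x^2+16\nu\|A_i\|_1x^2\sqrt{\rho_j}\ \le\ \tau/2+n^{-1/6}\nu\|A_i\|_1|x| .
\end{align*}
Sum over all such entries and use $\nu\sum_i\|A_i\|_1^2\le k$.

(iii) Each of the remaining nonzero entries, say $m'$ in number, satisfies
$$\tau^{1/3}\le400^{1/3}\big(|A_{ji}|\sqrt{w_i+\varepsilon}\big)^{2/3}(\rho_j+1)^{1/3}.$$
Summing and applying H\"older's inequality,
$$\tau m'^3\le400\Big(\sum_i\|A_i\|_1\sqrt{w_i+\varepsilon}\Big)^2\sum_jm_j(\rho_j+1).$$
Since $\sum_i(w_i+\varepsilon)\le\kappa_\lambda+3k\le4k$, the squared factor is at most $96a^2nk$ by (\ref{level}).
\end{proof}

\begin{remark}
In our application $\lambda\asymp(k/n)^2$, while $\rho_j$ and $w_i$ are on average at most of order $n/k$ and $k/n$. A typical local constant is then $O(1)$. The bound valid in all directions is only $1/\lambda\asymp(n/k)^2$.
\end{remark}

\section{Bounds on the Radius}\label{sec:main}

The conditions of Section~\ref{sec:opt} lead to two bounds.
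\begin{itemize}
\item {\bf A lower bound for every $E$.} A good isomorphism from $E$ onto a random space of Gluskin type produces a matrix with small $F$. Theorem~\ref{thm:cw} turns it into a sparse one, and a union bound excludes all sparse ones.
\item {\bf An upper bound for $\ell_p^n$.} An exchange-optimal basis splits any space into a large part, which is compared with $\ell_p$, and a small part, which is compared with a Euclidean space.
\end{itemize}

\subsection{The Lower Bound}

\begin{theorem}\label{thm:lower}
Every $n$-dimensional normed space $E$ satisfies
$$R(E)\ge\frac{c\,n^{2/3}}{\min\{\dv(E),\dv(E^*)\}^{1/6}\,\log^2n}.$$
\end{theorem}
\noindent{\bf Proof.} See Section~\ref{sec:lower}.

\medskip
Together with (F1), this gives a necessary condition for being a center.

\begin{corollary}\label{cor:center}
If $R(E)\le\rho\sqrt n$, then each of $E$ and $E^*$ has a subspace of dimension at least $cn/(\rho^6\log^{12}n)$ whose distance to a Euclidean space is at most $2$.
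\end{corollary}

\subsection{The Upper Bound}

The following splitting is of the type introduced in \cite{BS}.

\begin{theorem}\label{thm:split}
Let $1\le p\le2$ and $1\le k<n$. For all normed spaces $X$ and $Y$ of dimensions $n$ and $k$,
$$d\big(X,\ell_p^{n-k}\oplus_pY\big)\le C\Big(\frac{n\log n}{\sqrt k}+\sqrt k\;d(Y,\ell_2^k)\Big).$$
\end{theorem}
\noindent{\bf Proof.} See Section~\ref{sec:split}.

\subsection{The Case $E=\ell_p^n$}

\begin{theorem}\label{thm:lp}
Let $\alpha(p)=\frac12+\frac13\big|\frac1p-\frac12\big|$. For all $1\le p\le\infty$ and $n\ge2$,
$$c\,n^{\alpha(p)}(\log n)^{-3}\le R(\ell_p^n)\le C\,n^{\alpha(p)}(\log n)^3 .$$
\end{theorem}
\noindent{\bf Proof.} See Section~\ref{sec:lp}.

\begin{example}
The table compares $\alpha(p)$ with the exponents recalled in the introduction.
\begin{center}
\begin{tabular}{||c||c|c|c||}\hline
$p$ & $3$ or $3/2$ & $4$ or $4/3$ & $8$ or $8/7$\\ \hline
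earlier lower bound & $1/2$ & $1/2$ & $13/24$\\
$\alpha(p)$ & $5/9$ & $7/12$ & $5/8$\\
earlier upper bound & $9/14$ & $7/10$ & $17/22$\\ \hline
\end{tabular}
\end{center}
\end{example}

\begin{example}\label{ex:dv}
Let $q\ge2$ and $r=\min\{q,\log n\}$. The rows of any $S:\ell_2^n\to\ell_q^n$ have length at most $\|S\|$, so $\ell(S)\le(\E\|Sg\|_r^r)^{1/r}\le\sqrt r\,n^{1/r}\|S\|$. Thus
\begin{equation}\label{dvq}
\dv(\ell_q^n)\le Cn^{2/q}\log n .
\end{equation}
By Theorem~\ref{thm:lp}, $\ell_q^n$ has $\rho=n^{(1-2/q)/6}$ up to logarithms. Hence the exponent $6$ in Corollary~\ref{cor:center} cannot be lowered.
\end{example}

\section{Proofs of the Main Theorems}\label{sec:proof}

\subsection{The Lower Bound}

\subsubsection{Sparse matrices}

Let $N=n^3$ and let $\Gamma$ have independent $N(0,1/n)$ entries. Random polytopes and union bounds over coefficient matrices were used for distance problems in \cite{G,Sz,T}. We need an estimate that controls both $\kappa_\lambda$ and the numbers $\rho_j$.

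\begin{lem}\label{lem:gauss}
Fix $\lambda>0$, an $N\times n$ matrix $B$, and an orthogonal projection $\Pi$ of rank $n+r$ with $\Pi B=B$. Let $P=P_\lambda(\Gamma B)$, $\kappa=\tr P$ and $W_\lambda=n\tr(P\Gamma\Pi\Gamma^T)$. Each of the inequalities
$$W_\lambda\le2(\kappa^2+r\kappa)+3t,\qquad \kappa^2\le\tfrac52W_\lambda+2\kappa+4t$$
holds with probability at least $1-e^{-t}$.
\end{lem}
\begin{proof}
By Markov's inequality it suffices to prove
\begin{equation}\label{mgf}
\E\, e^{\frac38W_\lambda-\frac34(\kappa^2+r\kappa)}\le1,\qquad \E\, e^{-\frac58W_\lambda+\frac14\kappa^2-\frac12\kappa}\le1 .
\end{equation}
By Fatou's lemma we may assume that $B$ has rank $n$. In an orthonormal basis of the range of $\Pi$ that begins with a basis of the range of $B$, the restriction of $\sqrt n\,\Gamma$ is a standard Gaussian matrix $G=(G_1,G_2)$. Moreover $T:=\Gamma B/\sqrt\lambda=G_1D$ for a fixed invertible $D$, and
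$$P=(I+TT^T)^{-1},\qquad W_\lambda=\tr(G^TPG).$$

For $\eta=\pm1/2$ let $\phi(G)=G-\eta PG$. In the variables $(T,G_2)$ this is the map
$$(T,G_2)\mapsto\big(T-\eta h(T),\,(I-\eta P)G_2\big),\qquad h(T)=PT .$$
The derivative of $h$ is $H\mapsto PH(I+T^TT)^{-1}-h(T)H^Th(T)$. In the singular bases of $T$, with $p_i=(1+\sigma_i^2)^{-1}$, it sends $H_{ij}$ to $p_ip_j(H_{ij}-\sigma_i\sigma_jH_{ji})$. It is symmetric, with eigenvalues $p_ip_j(1\pm\sigma_i\sigma_j)$ for $i<j$ and $p_i^2(1-\sigma_i^2)$. These are bounded in absolute value by $\sqrt{p_ip_j}$ and $p_i$ respectively, and their sum is $\kappa^2-\sum_i p_i^2\sigma_i^2\in[\kappa^2-\kappa,\kappa^2]$.

Consequently $h$ is $1$-Lipschitz and $\phi$ is injective. The Jacobian of $\phi$ is $\prod(1-\eta\mu)$, where $\mu$ runs over the above eigenvalues and $r$ copies of each $p_i$. We have
$$\kappa^2+r\kappa-\kappa\le\sum\mu\le\kappa^2+r\kappa,\qquad\sum\mu^2\le\kappa^2+r\kappa .$$
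The change of variables formula gives
$$\E\Big[e^{(\|G\|_F^2-\|\phi(G)\|_F^2)/2}\prod(1-\eta\mu)\Big]\le1 .$$
As $P^2\preceq P$, the exponent is at least $(\eta-\eta^2/2)W_\lambda$. The inequality $\log(1-x)\ge-x-x^2$ for $|x|\le1/2$ now gives (\ref{mgf}).
\end{proof}

\begin{lem}\label{lem:unif}
There is an absolute constant $C_0\ge1$ with the following property. Fix an integer $n^{2/3}\le k\le n$, a number $n^{-2}\le\lambda\le1$, and a family $\mathcal O$ of at most $e^{k^2}$ matrices of size $3n\times n$ and norm at most $1$. With probability tending to $1$, all $|\gamma_j|\le2$ and
\begin{equation}\label{unif}
\max\Big\{\lambda n\sum_{j\in J}\rho_j,\ \lambda\kappa_1^2\Big\}\le C_0\big(\kappa_\lambda^2+k^2+\|A\|_0\log n\big)
\end{equation}
at $T=\Gamma AO$, for all $O\in\mathcal O$, all $|J|=k$ and all $A$ with entries in $[-n^2,n^2]$.
\end{lem}
\begin{proof}
Fix $O,J,A$ and let $t=20\|A\|_0\log n+3k^2$. Apply Lemma~\ref{lem:gauss} to $B=AO$. First take $r=k$ and let the range of $\Pi$ contain $\R^J$. This gives
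$$\lambda n\sum_{j\in J}\rho_j\le W_\lambda\le3\kappa_\lambda^2+k^2+3t .$$
Next take $r=0$ and use both levels $\lambda$ and $1$. Since $\lambda P_1\preceq P_\lambda$,
$$\lambda\kappa_1^2\le\tfrac52W_\lambda+2n+4t\le5\kappa_\lambda^2+2n+12t .$$
These bounds fail with probability at most $3e^{-t}$.

At most $n^{19m}$ admissible matrices $A$ have $m$ nonzero entries, all in $n^{-12}\mathbb Z$, and there are at most $e^{2k^2}$ pairs $(O,J)$. So the bounds hold for all of them with probability $1-O(e^{-k^2})$. Also $\max_j|\gamma_j|\le2$ with probability tending to $1$.

A general $A$ is rounded toward zero to this grid, which does not enlarge its support. Differentiating $P_\lambda$ shows that $\|P_\lambda(T)-P_\lambda(T')\|\le\lambda^{-1/2}\|T-T'\|$. Rounding therefore changes $P_\lambda$ and $P_1$ by at most $4n^{-7}$ in norm, and the resulting error is absorbed in $C_0k^2$.
\end{proof}

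We now remove the sparsity by raising $\tau$ gradually.

\begin{lem}\label{lem:cont}
There is an absolute constant $C_1\ge1$ with the following property. Let $1\le a\le\sqrt n$, $k\ge C_1(an)^{2/3}\log n$ and $\lambda=13C_0k^2/n^2\le1$. On the event of Lemma~\ref{lem:unif}, $F(A)>k/2$ for every $O\in\mathcal O$ and every $A$.
\end{lem}
\begin{proof}
Assumption~\ref{as} holds. Let $v(\tau)$ be the optimal value of $(\mathrm P_\tau)$. Suppose that $\tau\le1/k$ and $v(\tau)\le k$. Let $A$ be optimal and $m=\|A\|_0$. We claim that
\begin{equation}\label{claim}
y:=\tau m\log n/k\le1/20 .
\end{equation}
By (\ref{level}), the bound (\ref{unif}) applies to $A$. The numbers $\tau m_j/2$ are at most $1$ by Theorem~\ref{thm:cw}(i), and their sum is at most $k$. If $J$ indexes the $k$ largest $\rho_j$, it follows that
$$\sum_jm_j(\rho_j+1)\le m+\frac2\tau\sum_{j\in J}\rho_j\le\frac{2n}\tau\Big(1+\frac{m\log n}{k^2}\Big).$$
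Theorem~\ref{thm:cw}(iii) and $\tau k\le1$ give $\tau m\le2n^{-1/6}k+C(a^2n^2(1+y))^{1/3}$. Thus
$$y\le2n^{-1/6}\log n+(C/C_1)(1+y)^{1/3},$$
which proves (\ref{claim}) if $C_1$ is large. Testing $(\mathrm P_{2\tau})$ at $A$, we get $v(2\tau)\le v(\tau)+k/(20\log n)$.

Assume that some matrix has $F\le k/2$. Let $s=\lceil4\log_2n\rceil\le6\log n$ and $\tau_0=2^{-s}/k$. The matrix has $3n^4$ entries, so $v(\tau_0)\le k/2+3/k$. Through $s$ doublings of $\tau$ the value stays below $0.8k+3/k\le k$. At $\tau=1/k$, an optimal solution therefore satisfies (\ref{level}) and, by (\ref{claim}), $m\log n\le k^2$. Then (\ref{unif}) gives $\lambda n^2/4\le3C_0k^2$, contrary to the choice of $\lambda$.
\end{proof}

\subsubsection{Two small families of ellipsoids}

For a general space $E$, a bound on $\ell(S)$ does not give the bound on $\|S\|_F$ that we need. We therefore let the Euclidean structure depend on $S$, and show that it can be drawn from a small family fixed in advance. From now on $E$ is in the position (F2), with norm $\|\cdot\|$ and dual norm $\|\cdot\|_*$.

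\begin{lem}\label{lem:H}
There is a family $\mathcal H$ of at most $(181n)^n$ positive definite matrices of trace at most $7$ such that every $S:\ell_2^n\to E$ satisfies $\|H^{-1/2}S\|_F^2\le12\,\ell(S)^2$ for some $H\in\mathcal H$.
\end{lem}
\begin{proof}
Let $f=\frac12\|\cdot\|_*^2$ and
$$\psi(\theta)=\E f(\theta+g)+\frac{|\theta|^2}{2n},\qquad H(\theta)=\nabla^2\psi(\theta)\succeq I/n .$$
Gaussian integration by parts gives
$$H(\theta)-I/n=\E[\nabla f(\theta+g)g^T]=\E[f(\theta+g)(gg^T-I)].$$
Let $\|\theta\|_*,\|\theta'\|_*\le5$. Since $\|\nabla f(z)\|\le\|z\|_*$, the first formula gives $\tr H(\theta)\le1+\E\|g\|_*(5+\|g\|_*)\le7$. Since $|f(\theta+g)-f(\theta'+g)|\le\|\theta-\theta'\|_*(5+\|g\|_*)$, the second formula and Cauchy--Schwarz bound the operator norm of $H(\theta)-H(\theta')$ by $9\|\theta-\theta'\|_*$.

Let $\mathcal H$ consist of the matrices $H(\theta')$ for $\theta'$ in a $1/(18n)$-net of $5B_{E^*}$ in the norm $\|\cdot\|_*$. The volumetric bound gives the stated cardinality. Every $\theta\in5B_{E^*}$ has a net point with $H(\theta')\succeq H(\theta)/2$.

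The map $\nabla\psi$ has a smooth Lipschitz inverse $\vartheta$, with derivative $H(\vartheta(x))^{-1}$. For $\theta=\vartheta(x)$, convexity and Jensen's inequality give
$$\|x\|\|\theta\|_*\ge\psi(\theta)-\psi(0)\ge\tfrac12\|\theta\|_*^2-\tfrac12,$$
so $\|\vartheta(x)\|_*\le2\|x\|+1$. Now let $\ell(S)=1$. Integrating by parts again,
$$\E\tr\big(S^TH(\vartheta(Sg))^{-1}S\big)=\E\langle Sg,\vartheta(Sg)\rangle\le3 .$$
By Markov's inequality, for some $g$ this trace is at most $6$ and $\|Sg\|\le2$. Then $\vartheta(Sg)\in5B_{E^*}$, and the corresponding net point gives the required $H$.
\end{proof}

\begin{lem}\label{lem:Z}
Let $a^2=\dv(E^*)$ and let $1\le k_0\le n$ be an integer. There is a family $\mathcal Z$ of at most $\exp(Ca^2n^2/k_0)$ matrices of size $n\times3n$ and rank $n$, with columns in $B_E$, with the following property. For every $S:\ell_2^n\to E$ there are $Z\in\mathcal Z$ and an orthogonal projection $\Pi_0$ of rank $k_0$ such that
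$$\|(ZZ^T)^{-1/2}S(I-\Pi_0)\|_F^2\le9a^2\ell(S)^2/n .$$
\end{lem}
\begin{proof}
The statement does not depend on the coordinates on $E$, so in this proof we use those of Lemma~\ref{lem:frame}. The identity $\ell_2^n\to E^*$ has norm at most $1$, so $\E\|g\|_*\le a$. Let $\delta^2=k_0/n$. By (F3), $B_E$ contains a $\delta$-net $\mathcal N$ with $\log|\mathcal N|\le Ca^2n/k_0$. Let $\mathcal Z$ consist of all matrices $(x_1,\dots,x_{2n},Z_1)$ in which $Z_1$ has $n$ columns from $\mathcal N$. Then $ZZ^T=I+Z_1Z_1^T$.

For every $V:E\to\ell_2^n$,
$$\tr(VS)=\E\langle Sg,V^Tg\rangle\le\ell(S)\,a\|V\| .$$
By trace duality, the nuclear norm of $S:\ell_2^n\to E$ is at most $\beta=a\ell(S)$. That is, $S=\beta\,\E xy^T$ for some random $x\in B_E$ and $y\in B_2^n$. Let $x'$ be a point of $\mathcal N$ nearest to $x$, and put $S_1=\beta\,\E(x-x')y^T$. The singular values of $S_1$ sum to at most $\delta\beta$. If $\Pi_0$ projects onto its top $k_0$ right singular vectors, then
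$$\|S_1(I-\Pi_0)\|_F^2\le\delta^2\beta^2/k_0=\beta^2/n .$$
Following Maurey's empirical method, average $n$ independent copies of $\beta x'y^T$. For some outcome this gives $S-S_1=Z_1Y+S_2$ with $\|Y\|_F,\|S_2\|_F\le\beta/\sqrt n$. Both $(ZZ^T)^{-1/2}$ and $(ZZ^T)^{-1/2}Z_1$ are contractions, so the triangle inequality finishes the proof.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

Let $a^2=\dv(E^*)$ and set
$$k=\lceil C_1(an)^{2/3}\log n\rceil,\qquad\lambda=13C_0k^2/n^2,\qquad k_0=\lfloor k/8\rfloor .$$
Since $R(E)=R(E^*)$, it suffices to prove
\begin{equation}\label{goal}
R(E)^2\ge cn^2/(k\log^3n).
\end{equation}
If $\lambda>1$, then $k\ge cn$ and (\ref{goal}) follows from $R(E)\ge c\sqrt n$. So assume $\lambda\le1$.

\medskip\noindent\emph{The family $\mathcal O$.}
Let $b=C_2\log^{3/2}n$, with $C_2$ to be chosen. For $Z\in\mathcal Z$ and $H\in\mathcal H$ define
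$$M^{-1}=\frac1{a^2}(ZZ^T)^{-1}+\frac{b^2}nH^{-1},\qquad O=\frac1aZ^T(ZZ^T)^{-1}M^{1/2}.$$
Then $M^{1/2}=aZO$, and $\|O\|\le1$ because $M\preceq a^2ZZ^T$. The family $\mathcal O$ of these matrices does not depend on $\Gamma$, and
$$\log|\mathcal O|\le Cn\log n+Ca^2n^2/k_0\le k^2 .$$

\noindent\emph{The random space.}
Let $X$ have unit ball $\Gamma B_1^N$. With probability tending to $1$,
\begin{equation}\label{fresh}
\ell(S)\le4\sqrt n\,\|S\|_{X\to E}\qquad\mbox{for all }S .
\end{equation}
Indeed, for a fixed $S$ with $\ell(S)=1$, (F4) gives $\max_j\|S\gamma_j\|\ge1/(2\sqrt n)$ with probability at least $1-e^{-cN}$. Take a union bound over a $1/(8\sqrt n)$-net of the unit sphere of the norm $\ell$, of size at most $(17\sqrt n)^{n^2}$. When all $|\gamma_j|\le2$, we have $\|(S-S')\gamma_j\|\le2\ell(S-S')$, and (\ref{fresh}) follows. Fix $\Gamma$ of rank $n$ satisfying (\ref{fresh}) and the conclusion of Lemma~\ref{lem:unif}.

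\medskip\noindent\emph{From an isomorphism to a matrix.}
Let $T:E\to X$ be an isomorphism of norm $1$, and put $S=T^{-1}$ and $D=\|S\|_{X\to E}$. Choose $H,Z,\Pi_0$ for $S$ by Lemmas \ref{lem:H} and \ref{lem:Z}. The columns of $TZ$ lie in $B_X$, so $aTZ=\Gamma A$ for a matrix $A$ with all $\|A_i\|_1\le a$. Put $\widehat T=TM^{1/2}=\Gamma AO$. We estimate the three terms of $F(A)$.

The third term is at most $3na^2\nu=k/8$.

For the second, choose an orthogonal $U$ with $\tr(U^TT)=\sum_i\sigma_i(T)$. By (F2) and the usual bound on a maximum of Gaussian variables,
$$\sum_i\sigma_i(T)=\E\langle Tg,Ug\rangle\le\E\Big[\|g\|\max_j|\langle\gamma_j,Ug\rangle|\Big]\le Cn\log^{3/2}n .$$
Let $r=\lceil n/64\rceil$. Since $M\preceq nH/b^2$ and $\tr H\le7$,
$$\sigma_{2r-1}(\widehat T)\le\frac{\sqrt n}b\,\sigma_r(T)\,\sigma_r(H^{1/2})\le\frac{C\log^{3/2}n}b\le\frac18$$
for a suitable $C_2$. Hence $n-\kappa_1(\widehat T)\le2r-2+n/64\le n/16$, and the second term is at most $k/8$.

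Lemma~\ref{lem:cont} now forces $\kappa_\lambda(\widehat T)>k/4$. On the other hand, $P_\lambda(\widehat T)$ is dominated both by $I$ and by $\lambda S^TM^{-1}S$. Therefore
$$\kappa_\lambda(\widehat T)\le k_0+\lambda\|M^{-1/2}S(I-\Pi_0)\|_F^2\le\frac k8+\lambda(9+12b^2)\frac{\ell(S)^2}n .$$
By (\ref{fresh}), $D^2\ge ck/(\lambda b^2)$, which gives (\ref{goal}). \qed

\subsection{The Upper Bound}

\subsubsection{Proof of Theorem~\ref{thm:split}}\label{sec:split}

We need a restricted invertibility estimate of a known type (compare \cite{NY}). We prove it by the barrier method of \cite{BSS}.

\begin{lem}\label{lem:ri}
Let $G\succ0$ be $n\times n$ with $\tr G^{-1}\le t$, and let $k<n$. Then $G$ has a principal submatrix of size $n-k$ whose eigenvalues are at least $k/t$.
\end{lem}
\begin{proof}
If $n\ge2$, then $G\succ I/t$. Let $B=(G-I/t)^{-1}$ have eigenvalues $b_j$, and put $r=\tr B^2/\tr B$. By Jensen's inequality,
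$$t\ge\sum_j\frac{b_j}{1+b_j/t}\ge\frac{\tr B}{1+r/t},$$
so $\tr B-r\le t$. Choose $i$ with $(B^2)_{ii}/B_{ii}\ge r$. Deleting row and column $i$ from $G-I/t$ leaves a positive definite matrix whose inverse has trace $\tr B-(B^2)_{ii}/B_{ii}\le t$. Repeat this step $k$ times.
\end{proof}

Apply Lemma~\ref{lem:ri} to the matrix $G$ of Lemma~\ref{lem:basis}, and project $G$-orthogonally onto the span of the $n-k$ selected basis vectors. This gives coordinates $u=(u_1,u_2)\in\R^{n-k}\times\R^k$ in which
$$B_1^{n-k}\times\{0\}\subset B_X,\qquad |u_1|^2\le\omega:=\frac{Cn\log^2n}k\quad\mbox{on }B_X .$$
Over $\Sigma\in\conv\{uu^T:u\in B_X\}$ with $\Sigma_{22}\succ0$, maximize
$$\log\det\Sigma_{22}+\frac k\omega\tr\big(\Sigma_{11}-\Sigma_{12}\Sigma_{22}^{-1}\Sigma_{21}\big).$$
The second term lies in $[0,k]$, so the maximum is attained. Pass to the coordinates
$$z=u_1-\Sigma_{12}\Sigma_{22}^{-1}u_2,\qquad y=\Sigma_{22}^{-1/2}u_2,$$
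which fix $B_1^{n-k}\times\{0\}$. First-order optimality in the direction $uu^T-\Sigma$ gives
$$|y|^2+\frac k\omega|z|^2\le2k\qquad\mbox{on }B_X .$$
For a random $u\in B_X$ with second moment $\Sigma$, we have $\E yy^T=I$ and $\E zy^T=0$. Hence for every unit vector $\theta\in\R^k$, the point $(0,\theta)=\E[\langle y,\theta\rangle u]$ lies in $B_X$, because $\E|\langle y,\theta\rangle|\le1$. Altogether,
$$(B_1^{n-k}\times\{0\})\cup(\{0\}\times B_2^k)\ \subset\ B_X\ \subset\ \sqrt{2\omega}\,B_2^{n-k}\times\sqrt{2k}\,B_2^k .$$
Represent $Y$ on $\R^k$ so that $|y|\le\|y\|_Y\le d(Y,\ell_2^k)|y|$. The map $(x,y)\mapsto(n^{1/p-1}x,y)$ from $\ell_p^{n-k}\oplus_pY$ to $X$ has norm at most $2$. Its inverse has norm at most $\sqrt{2n\omega}+\sqrt{2k}\,d(Y,\ell_2^k)$. \qed

\subsubsection{Proof of Theorem~\ref{thm:lp}}\label{sec:lp}

By duality we may take $1\le p\le2$. Let $q$ be the conjugate exponent, so that $\alpha(p)=\frac23-\frac1{3q}$. The lower bound follows from Theorem~\ref{thm:lower} and (\ref{dvq}).

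For the upper bound we use the fact that $\ell_p$ absorbs small Euclidean summands. This, and the decomposition argument below, go back to Bennett, Dor, Goodman, Johnson and Newman \cite{BDGJN}. We include a proof to track the dependence on $q$.

\begin{lem}\label{lem:absorb}
Let $q<\infty$, $s=2^h$ with $h\ge1$, and $b\ge C_3hs^{q/2}$. Then $d(\ell_p^b\oplus_p\ell_2^s,\ell_p^{b+s})\le Cq$.
\end{lem}
\begin{proof}
Given $s'$, let $b'=\lceil Cs'^{q/2}\rceil$. By (F5) there is a $b'\times s'$ matrix $G$ with singular values in $[\sqrt{b'}/2,2\sqrt{b'}]$ and $\|G\|_{2\to q}\le4\sqrt q\,b'^{1/q}$. Then $G/(2b'^{1/p}):\ell_2^{s'}\to\ell_p^{b'}$ has norm at most $1$. Its left inverse $2b'^{1/p}(G^TG)^{-1}G^T$ has norm at most $32\sqrt q$.

Let $W_j$ be the $\ell_p$-sum of $2^{h-j}$ copies of $\ell_2^{2^j}$, so that $W_0=\ell_p^s$ and $W_h=\ell_2^s$. Put $W=W_0\oplus_p\cdots\oplus_pW_{h-1}$. Since $2^{h-j}2^{jq/2}\le s^{q/2}$, taking direct sums gives $U:W\to\ell_p^b$ and $V:\ell_p^b\to W$ with $VU=I$, $\|U\|\le1$ and $\|V\|\le32\sqrt q$.

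The norms of $W_j$ and $W_{j-1}$ on $\R^s$ differ by a factor of at most $\sqrt2$. Hence the shift
$$\Psi:W\oplus_p\ell_2^s\to W\oplus_p\ell_p^s,\qquad(w_0,\dots,w_{h-1};w_h)\mapsto(w_1,\dots,w_h;w_0),$$
and its inverse have norm at most $\sqrt2$. Send $(x,y)\in\ell_p^b\oplus_p\ell_2^s$ to
$$(x-UVx+Uw',\,y'),\qquad\mbox{where }(w',y')=\Psi(Vx,y).$$
The inverse map is given by the same formula with $\Psi^{-1}$. Both have norm at most $C\sqrt q$.
\end{proof}

Let $m=\lfloor n^{2/3}\rfloor$. Let $s\ge1$ be the largest power of $2$ not exceeding $(n^{1/3}/(C_4\log n))^{2/q}$, where $C_4$ is large. Let $Y$ be the $\ell_p$-sum of $m$ copies of $\ell_2^s$, and put $k=ms$.

If $s=1$, then $\ell_p^n=\ell_p^{n-k}\oplus_pY$. Otherwise $q\le\log n$, and we apply Lemma~\ref{lem:absorb} in each of $m$ disjoint blocks of $\lfloor n/m\rfloor$ coordinates. In both cases
$$d(\ell_p^n,\ell_p^{n-k}\oplus_pY)\le C\log n .$$
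Furthermore,
$$\frac{c\,n^{\frac23+\frac2{3q}}}{\log n}\le k\le n^{\frac23+\frac2{3q}},\qquad d(Y,\ell_2^k)\le m^{\frac12-\frac1q}\le n^{\frac13-\frac2{3q}} .$$
Theorem~\ref{thm:split} now gives $d(X,\ell_p^n)\le Cn^{\frac23-\frac1{3q}}\log^{5/2}n$ for every $n$-dimensional $X$. \qed

\end{document}
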